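\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{conjecture}[lemma]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\IH}{\mathit{IH}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
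\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Theta divisors with a point of maximal multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(A,\Theta)$ be an indecomposable complex principally polarized abelian variety of dimension $g$, and let $x\in\Theta$ have multiplicity $(g+1)/2$. This has been conjectured to happen only for hyperelliptic Jacobians and intermediate Jacobians of cubic threefolds. We show that if $g\geq 9$ and the minimal exponent of $\Theta$ is at least $2+8/(g+1)$ on a punctured neighbourhood of $x$, then $A$ has complex multiplication. If $g\geq 7$ and the minimal exponent is at least $3$ at all non-isolated singular points other than $x$, then $A$ has complex multiplication and $\Sing(\Theta)$ has dimension exactly $g-6$. In particular, the conjecture holds for theta divisors with isolated singularities.
\end{abstract}

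\maketitle

\section{Introduction}

Let $(A,\Theta)$ be a complex principally polarized abelian variety (ppav) of dimension $g$. Koll\'ar \cite{K95} proved that no point of $\Theta$ has multiplicity larger than $g$, and by Smith--Varley \cite{SV96} this value is reached only on products of elliptic curves. When the pair is indecomposable, $\Theta$ has rational singularities by Ein--Lazarsfeld \cite{EL97}, and Lozovanu \cite{Loz20} lowered the bound to $g-2$ for $g\geq 4$. Much of the interest in such bounds comes from the hope that their extremal cases single out geometric loci in moduli. The expected statement is the following, see \cite{C08a}, \cite{SY} and \cite{MeP26}.

\begin{conjecture}\label{conj}
Let $(A,\Theta)$ be an indecomposable ppav of dimension $g\geq 3$. Then
\[
\mult_x(\Theta)\ \leq\ \frac{g+1}{2}\quad\text{for all } x\in A .
\]
Equality holds only for Jacobians of hyperelliptic curves of odd genus and for intermediate Jacobians of smooth cubic threefolds.
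\end{conjecture}

Casalaina-Martin \cite{C08b} proved this for $g\leq 5$. Later progress is best described through the minimal exponent $\alpha_y(\Theta)$, which is $r/2$ for a quadric cone of rank $r$ and $\infty$ at a smooth point. Musta\c t\u a--Popa \cite{MP19a} obtained the inequality for isolated singularities from the Hodge ideal $I_1(\Theta)$, whose zero set is $\{\alpha_y(\Theta)<2\}$. Recently, Meng--Popa \cite{MeP26} and Huang--Jiang \cite{HJ26} proved that this ideal, if nontrivial, defines an integral generic vanishing subscheme. Meng--Popa deduce that the generic vanishing conjecture of \cite{PP08} implies all of Conjecture~\ref{conj} except for one case, in which
\[
\mult_x(\Theta)\ =\ \frac{g+1}{2}\qquad\text{and}\qquad \alpha_y(\Theta)\ \geq\ 2\quad\text{for all } y\neq x .
\]
Here the subscheme is the reduced point $x$, so classifying generic vanishing subschemes gives no information. This is the case that contains the cubic threefolds, and it is the subject of this paper. Our main result says that a slightly stronger inequality near $x$ forces complex multiplication, in the sense that the Mumford--Tate group of $A$ is a torus.

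\begin{theorem}\label{thm:cm}
Let $(A,\Theta)$ be an indecomposable ppav of dimension $g\geq 9$, and let $x$ be a point with $\mult_x(\Theta)\geq (g+1)/2$. Suppose that
\[
\alpha_y(\Theta)\ \geq\ 2+\frac{8}{g+1}
\]
for all $y\neq x$ in some neighbourhood of $x$. Then $A$ has complex multiplication.
\end{theorem}

Thus the ten-dimensional family of cubic threefolds has no analogue of this kind in higher dimensions.

\begin{corollary}\label{cor:finite}
In each dimension only finitely many ppavs satisfy the assumptions of Theorem~\ref{thm:cm}, and they are defined over number fields.
\end{corollary}

When the exponent is at least $3$, we can also determine the dimension of the singular locus. It turns out to be the same as for a general Prym variety.

\begin{theorem}\label{thm:sing}
Let $(A,\Theta)$ be an indecomposable ppav of dimension $g\geq 7$, and let $x$ be a point with $\mult_x(\Theta)\geq (g+1)/2$. Suppose that $\alpha_y(\Theta)\geq 3$ at every non-isolated singular point $y\neq x$. Then $A$ has complex multiplication and
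\[
\dim\Sing(\Theta)\ =\ g-6 .
\]
Moreover, at some point $\Theta$ has the local equation $y_1^2+\dots+y_6^2=0$.
\end{theorem}

For isolated singularities, the estimate $\mult_x(\Theta)\leq (g!)^{1/g}+1$ of \cite{Loz20} leaves the dimensions $7$ and $9$ open, see also \cite{CGS17}. Theorem~\ref{thm:sing} excludes them. Together with \cite{MP19a} and \cite{C08b}, this gives:

\begin{corollary}
Conjecture~\ref{conj}, including its equality case, holds whenever $\Theta$ has isolated singularities.
\end{corollary}

These results do not settle the equality case in general. We do not treat exponents in the range $2\leq\alpha_y(\Theta)<2+8/(g+1)$ near $x$, and we do not determine which abelian varieties with complex multiplication occur.

The proofs start from the fact that all sections of $2\Theta$ are even. At a point of multiplicity $(g+1)/2$, this produces extra classes in the intersection cohomology of $\Theta$. Using Poincar\'e duality and Hodge symmetry, we turn them into second order theta functions $s_{ij}$ such that
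\[
s_{ij}\ =\ s_{ji}\ =\ z_iz_j+O(z^4),\qquad \sum_j\frac{\partial}{\partial z_j}\Big(\frac{s_{ij}}{\theta^2}\Big)\ =\ 0 .
\]
The rows of this matrix span a space of cohomology classes on which $H^{1,1}(A)$ acts as a full matrix algebra. We show that $H^{2,0}(A)$ and $H^{0,2}(A)$ act by zero, which is possible only with complex multiplication. For Theorem~\ref{thm:sing} we find a second differential equation for the $s_{ij}$. Its first nontrivial term at $x$ carries the factor $g-5$, and this is what separates the cubic threefolds from the higher-dimensional cases.

\subsection*{History}
Playing Hodge ideals against the evenness of $|2\Theta|$ is an idea of Musta\c t\u a--Popa \cite{MP19a}. The study of the functions on $A\setminus\Theta$ as a module over the invariant differential operators goes back to Nakayashiki \cite{N91}. For projective hypersurfaces with isolated singularities, Dimca--Saito \cite{DS} related defects of linear systems, Jacobian syzygies and the minimal exponent. Lemmas~\ref{lem:quadratic} and~\ref{lem:quintic} follow the same principle.

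\section{Notation and preparations}

We work over $\CC$, with left $\sD$-modules, and make local computations with analytic germs. We use Saito's mixed Hodge modules \cite{S88}, \cite{S90}. Let $\Delta$ be a reduced divisor with local equation $h$ on a smooth variety $Y$ of dimension $n$, and put $\sM_\Delta=\sO_Y(*\Delta)$. The following facts are known.

\smallskip
\noindent (H1) For rational $0<a\leq 1$, the module $\sM_\Delta h^{-a}$ is a filtered direct summand of a mixed Hodge module, with $F_k=I_k(a\Delta)h^{-k-a}$. The Hodge ideal $I_k(a\Delta)$ is trivial at $y$ if and only if $\alpha_y(\Delta)\geq k+a$ \cite[Corollary~C]{MP20}. If $\Delta$ has multiplicity $m$ along a subvariety of codimension $r$, then $I_k(\Delta)$ vanishes along it to order at least $\min\{m-1,(k+1)m-r\}$ \cite[Theorem~E]{MP19a}.

\smallskip
\noindent (H2) Put $\sN_\Delta=W_{n+1}\sM_\Delta$. Then $\sN_\Delta/\sO_Y=\mathrm{IC}_\Delta(-1)$. We have $F_k\sN_\Delta=\sO_Y((k+1)\Delta)$ at $y$ if and only if $\alpha_y(\Delta)>k+1$ \cite[Corollary~5.10]{O23}. For $k=0$ this means that $\Delta$ has rational singularities.

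\smallskip
\noindent (H3) Let $Y$ be projective, and write $\HH^k(\sM)$ for the hypercohomology of the de Rham complex of $\sM$, placed in degrees $0,\dots,n$. It is a mixed Hodge structure. The hypercohomology of
\[
F_0\sM\otimes\Omega^p\longrightarrow F_1\sM\otimes\Omega^{p+1}\longrightarrow\cdots
\]
injects into it, with image $F^p$. We have $\HH^k(\sM_\Delta)=H^k(Y\setminus\Delta)$, and the image of $\HH^k(\sN_\Delta)$ in this group is $W_{k+1}$. By Saito's vanishing theorem, the graded pieces of the de Rham complex, twisted by the inverse of an ample line bundle, have no hypercohomology in degrees less than $n$.

\smallskip
\noindent (H4) Let $B=\bigoplus_{j\geq 0}\sO_Y\partial_t^j\delta$ be the module of the graph of $h$, with its $V$-filtration. The eigenvalues of $\partial_tt$ on $B/V^1B$ are less than $1$. We have $\partial_t^2\delta\in V^1B$ at $y$ if $\alpha_y(\Delta)\geq 3$, and $v\partial_t^2\delta\in V^1B$ implies $v\in I_2(\Delta)$ \cite[Theorem~A and \S6]{MP20}.

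\smallskip
A class in a mixed Hodge structure has \emph{type} $(p,q)$ if it lies in the summand $I^{p,q}$ of Deligne's splitting. This splitting is compatible with morphisms and tensor products \cite{PS08}.

We also need to compare a divisor with its tangent cone. Let $h$ be a germ at $0\in\CC^n$ with leading form $P$ of degree $m$. Write $E=\sum z_i\partial_i$ and $dz=dz_1\wedge\dots\wedge dz_n$. A germ $w$ of $\sM_\Delta h^{-a}$ has a formal expansion $\sum w_\chi$, where $w_\chi\in\CC[z,1/P]P^{-a}$ and the form $w_\chi\,dz$ is homogeneous of degree $\chi$. Let $\nu(w)$ be the least $\chi$ that occurs, so that
\[
\nu(vh^{-\gamma})\ =\ \mult_0(v)+n-\gamma m .
\]
Let $V^\bullet$ be the Kashiwara--Malgrange filtration of $\sM_\Delta h^{-a}$ along the origin, indexed so that $E+n-\chi$ is nilpotent on $\gr_V^\chi$.

\begin{lemma}\label{lem:special}
With this notation:
\begin{enumerate}
\item If $w\in F_kV^\chi$, then $\nu(w)\geq\chi$, and $w_\chi$ lies in $F_k$ of the module $\CC[z,1/P]P^{-a}$.
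\item $F_k=F_kV^0+\sum_i\partial_iF_{k-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $V^\chi$ is finitely generated over $V^0\sD$, and $V^{\chi+1}=\m V^\chi$ for large $\chi$. So $\nu$ is arbitrarily large on $V^N$ for large $N$. For $w\in V^\chi$ there is a polynomial $b$ with roots at least $\chi$ such that $b(E+n)w\in V^N$. Looking at the leading term, we get $b(\nu(w))=0$, hence $\nu(w)\geq\chi$.

Therefore $w\mapsto w_\chi$ is a $\sD$-linear map from the Verdier specialization $\bigoplus\gr_V^\chi$ to $\CC[z,1/P]P^{-a}$. The source carries the induced Hodge filtration \cite[2.30]{S90}. Its restriction to $\{P\neq0\}$ is the rank one connection generated by $P^{-a}$, and the target is the direct image of this restriction. So our map is a multiple of the adjunction morphism, which is filtered. This proves (1).

Chen--Dirks \cite[Theorem~1.1]{CD23} prove that the Koszul complex of the $\partial_i$ ending in $\gr_V^\chi$ is filtered acyclic for $\chi<0$. In particular $F_k\gr_V^\chi=\sum\partial_iF_{k-1}\gr_V^{\chi+1}$ for $\chi<0$, which gives (2).
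\end{proof}

\section{A symmetric matrix of second order theta functions}

From now on $(A,\Theta)$ is an indecomposable ppav of dimension $g\geq 7$, and $x$ is a point of multiplicity $m\geq (g+1)/2$. We assume that $\alpha_y(\Theta)>2$ on a punctured neighbourhood of $x$, as is the case in both theorems. The goal of this section is to construct the matrix $(s_{ij})$.

Write $\sM=\sM_\Theta$, $\sN=\sN_\Theta$ and $U=A\setminus\Theta$. By \cite{EL97}, $F_0\sN=F_0\sM=\sO_A(\Theta)$. By \cite[Theorem~28.2]{MP19a}, the sheaves $F_k\sM$ and their twists by $\mathrm{Pic}^0(A)$ have no higher cohomology. A subscheme whose ideal has this property after twisting by $2\Theta$ is integral, by \cite[Theorem~A]{MeP26} or \cite[Theorem~1.3]{HJ26}. Since $x$ is an isolated zero of $I_1(\Theta)$, we get $I_1(\Theta)=\m_x$. Then (H1) gives
\[
g\ =\ 2m-1,\qquad m\geq 4,\qquad \alpha_y(\Theta)\geq 2\ \text{ for all } y\neq x .
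\]
If $\Theta$ is chosen symmetric, then $x=-x$. After a translation we may assume that $x=0$ and that $\Theta$ is still symmetric.

Choose linear coordinates $z_i$ and a theta function $\theta$ for $\Theta$ such that $|\theta|^2e^{-\pi|z|^2}$ is periodic. Subscripts on $\theta$, on $\varphi=\log\theta$ and on $P$ below denote partial derivatives. The functions $\varphi_{ij}$ and
\[
\psi_i\ =\ \varphi_i-\pi\bar z_i
\]
are periodic. The function $\theta$ is even or odd, so
\[
\theta\ =\ P+G+O(z^{m+4}),\qquad \deg P=m,\quad\deg G=m+2 .
\]
Let $X=\{P=0\}\subseteq\PP=\PP^{g-1}$. Superscripts $\pm$ denote eigenspaces of the involution $-1$ of $A$. Sections of $2\Theta$ are even and $g$ is odd, so (H3) gives
\begin{equation}\label{eq:even}
F^{g-1}H^g(U)\ =\ H^0(F_1\sM)\,dz\ \subseteq\ H^g(U)^- .
\end{equation}

\subsection{The residue at the origin}
Put $K=H^{g-1}(\PP\setminus X)(-1)$. Its weights are at least $g+2$. For a germ $w$ of $\sM$ at the origin, define
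\[
\Res(w)\ =\ [\iota_E(w_0\,dz)]\ \in\ K .
\]
This map is surjective. It kills partial derivatives, even germs, and germs with $\nu>0$.

\begin{lemma}\label{lem:cone}
The hypersurface $X$ is reduced and $\alpha(X)\geq 2$. The map $\ell\mapsto\Res(\ell/\theta^2)$ identifies the space $S_1$ of linear forms with $F^{g-1}K$.
\end{lemma}

\begin{proof}
We have $\ell/\theta^2\in F_1\sM$, while $\nu\geq m-2>0$ on $\sum\partial_iF_0\sM$. By Lemma~\ref{lem:special}, $\ell/P^2$ lies in $F_1\CC[z,1/P]$ for all $\ell$. So $X$ is reduced and $I_1(X)$ is trivial. Now $F^{g-1}K$ is computed by the complex
\begin{equation}\label{eq:bott}
\Omega_\PP^{g-2}(m)\longrightarrow\Omega_\PP^{g-1}(2m)=\sO_\PP(1),
\end{equation}
whose first term has no cohomology by Bott's formula.
\end{proof}

Blow up the origin and remove the strict transform of $\Theta$. What remains of the exceptional divisor is $\PP\setminus X$. Pushing the residue along it forward to $A$ gives a surjection of mixed Hodge modules $r:\sM\to\delta_0\otimes K$, which induces $\Res$ on top de Rham cohomology. By weights, $r$ kills $\sN$. As $H^{g+1}(U)=0$, we obtain a morphism of mixed Hodge structures
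\[
q:\ \HH^{g+1}(\sN)\ \longrightarrow\ \HH^{g+1}(\ker r)\ =\ K/\Res H^g(U) .
\]
By \eqref{eq:even}, $F^{g-1}$ of the target is still $S_1$. We compute $q$ using $C^\infty$ forms with coefficients in $\sM$. If $\Psi$ is such a $g$-form and $d\Psi$ has coefficients in $\sN$, then $q[d\Psi]$ is the residue of the $(g,0)$-part of $\Psi$, with $\bar z$ set equal to $0$.

For example, let $s/\theta^2\in H^0(F_1\sN)$. Taking $\Psi=\psi_k\,s\,dz/\theta^2$, we get
\begin{equation}\label{eq:hess}
-2\pi\,q\Big(d\bar z_k\wedge\frac{s\,dz}{\theta^2}\Big)\ =\ 2\Res\Big(\frac{\varphi_ks}{\theta^2}\Big)\ =\ \Res\Big(\frac{\partial_ks}{\theta^2}\Big)\ =\ \sum_j\partial_j\partial_ks(0)\,z_j .
\end{equation}

By (H2) there is a long exact sequence
\[
H^k(A)\longrightarrow\HH^k(\sN)\longrightarrow \IH^{k-1}(\Theta)(-1)\longrightarrow H^{k+1}(A) .
\]
The involution acts on $H^k(A)$ by $(-1)^k$. Together with hard Lefschetz on $A$, this gives
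\begin{gather*}
\gr^W_g\HH^{g-1}(\sN)^+=\IH^{g-2}(\Theta)^+(-1),\qquad \gr^W_{g+1}\HH^{g}(\sN)^-=\IH^{g-1}(\Theta)^-(-1),\\
\HH^{g+1}(\sN)^+=\IH^{g}(\Theta)^+(-1).
\end{gather*}
Types in intersection cohomology will always include this Tate twist.

\begin{lemma}\label{lem:defect}
The map $q$ sends $F^{g-1}\HH^{g+1}(\sN)^+$ onto $S_1$. Moreover, $F_1\sN_X=\sO_\PP(2X)$.
\end{lemma}

\begin{proof}
By (H2), the origin is isolated in the support of $F_1(\sM/\sN)$. So the germ $\ell\,dz/\theta^2$, extended by zero, defines a class $\tau_\ell\in F^{g-1}\HH^g(\sM/\sN)^+$ with $r(\tau_\ell)=\ell$. Its image under the connecting map to $\HH^{g+1}(\sN)^+$ is sent to $\ell$ by $q$. This proves the first claim.

By \eqref{eq:even}, the connecting map is injective on $F^{g-1}\HH^g(\sM/\sN)^+$. Its target is pure of weight $g+2$, so $\tau_\ell\in W_{g+2}$. Hence the class of $\ell\,\iota_Edz/P^2$ lies in $W_gH^{g-1}(\PP\setminus X)$, and it dies in $\HH^{g-1}(\sM_X/\sN_X)$. Since $F_0(\sM_X/\sN_X)=0$, the global sections of $F_1(\sM_X/\sN_X)\otimes\Omega^{g-1}$ inject into this group. Thus all these forms have coefficients in $F_1\sN_X$. They generate $\Omega_\PP^{g-1}(2X)$, and the second claim follows.
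\end{proof}

\begin{lemma}\label{lem:quadratic}
A quadratic vector field $\kappa$ with $\dv(\kappa/P^2)=0$ is of the form $\ell E$. No nonzero homogeneous vector field with coefficients of degree at most $2$ annihilates $P$.
\end{lemma}

\begin{proof}
The form $\iota_E\iota_\kappa dz/P^2$ is a closed section of $\Omega_\PP^{g-2}(2X)$. Such sections inject into $F^{g-3}\HH^{g-2}(\sN_X)$, by Lemma~\ref{lem:defect} and because $\Omega_\PP^{g-3}(m)$ has no cohomology. As $H^{g-2}(\PP)=0$, this group injects into $\IH^{g-3}(X)$. By hard Lefschetz, the hyperplane class maps it injectively to $F^{g-2}\HH^g(\sN_X)$. The latter is computed by \eqref{eq:bott} and is zero. So $\kappa\wedge E=0$, that is, $\kappa=\ell E$.

For the second claim we may multiply by a form and assume that $\kappa$ is quadratic. If $\kappa P=0$, then $\dv(\kappa)/P^2=\dv(\kappa/P^2)$ has zero residue, so it vanishes by Lemma~\ref{lem:cone}. Then $\kappa=\ell E$, and $\kappa P=0$ forces $\ell=0$.
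\end{proof}

\subsection{Construction of the matrix}
Let $L$ be the class of $\Theta$, a multiple of $\sum dz_k\wedge d\bar z_k$, and let $(\ ,\ )$ be the Poincar\'e pairing on $\IH^*(\Theta)$.

\begin{proposition}\label{prop:matrix}
There are functions $T_{ij}=s_{ij}/\theta^2\in H^0(F_1\sN)$ such that
\[
s_{ij}\ =\ s_{ji}\ =\ z_iz_j+O(z^4),\qquad \sum_j\partial_jT_{ij}\ =\ 0 .
\]
The closed forms $\omega_i=\sum_jT_{ij}\,\iota_{\partial_j}dz$ have type $(g-2,2)$ in $\HH^{g-1}(\sN)^+$. Their images in $\IH^{g-2}(\Theta)$ are primitive and orthogonal to the kernel of $q$ on $\IH^g(\Theta)^+$.
\end{proposition}

\begin{proof}
For $k>g$ we have $F^g\HH^k(\sN)=H^{k-g}(\sO_A(\Theta))=0$. So $F^{g-1}\HH^{g+1}(\sN)^+$ consists of classes of type $(g-1,3)$. On this space write $q=\sum q_iz_i$. By Poincar\'e duality and Hodge symmetry, there is a unique $\omega_i\in\HH^{g-1}(\sN)^+$ of type $(g-2,2)$ with
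\begin{equation}\label{eq:dual}
(y,\overline{\omega_i})\ =\ q_i(y)\qquad\text{for all } y\in F^{g-1}\HH^{g+1}(\sN)^+ .
\end{equation}
It is orthogonal to $\ker q$, and it is nonzero by Lemma~\ref{lem:defect}. It is primitive, because $L^2\omega_i$ lies in $F^g\HH^{g+3}(\sN)=0$. Since $H^1(\sO_A(\Theta))=0$, it is represented by a closed form with coefficients $T_{ij}\in H^0(F_1\sN)$. The numerators $s_{ij}$ are even and vanish at the origin.

Next we prove the symmetry. We have $F^{g-1}\HH^g(\sN)=H^0(F_1\sN)\,dz$, and $T_{ij}\,dz=dz_j\wedge\omega_i$ has type $(g-1,2)$. By \eqref{eq:hess} and \eqref{eq:dual}, for every $s/\theta^2\in H^0(F_1\sN)$ the number
\[
\Big(\frac{s\,dz}{\theta^2},\ \overline{dz_j\wedge\omega_i}\Big)
\]
is a fixed multiple of $\partial_i\partial_js(0)$. This is symmetric in $i$ and $j$. So the conjugate of $(T_{ij}-T_{ji})\,dz$ is orthogonal to all classes of type $(g-1,2)$ in $\IH^{g-1}(\Theta)^-$. Hence $(T_{ij}-T_{ji})\,dz$ vanishes in $\gr^W_{g+1}$. Having type $(g-1,2)$, it vanishes in $\HH^g(\sN)$, and therefore $T_{ij}=T_{ji}$.

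By Lemma~\ref{lem:quadratic}, the quadratic part of $s_{ij}$ is $\ell_iz_j$, and by symmetry it is $cz_iz_j$ for a constant $c$. If $c=0$, then \eqref{eq:hess} gives $(L\omega_i,\overline{\omega_i})=q_i(L\omega_i)=0$. This contradicts the Hodge--Riemann relations. We finish by dividing all $\omega_i$ by $c$, after which \eqref{eq:dual} holds up to a common nonzero factor.
\end{proof}

We fix the following notation:
\[
\xi_i=\sum_js_{ij}\partial_j,\qquad D_i=\dv(\xi_i)=2mz_i+O(z^3),\qquad b_{iu}=\sum_jT_{ij}\varphi_{ju} .
\]
The equation in Proposition~\ref{prop:matrix} says that
\begin{equation}\label{eq:tangent}
\xi_i(\theta)\ =\ \tfrac12D_i\,\theta .
\end{equation}

\subsection{Local consequences}
The fields $\xi_i$ are tangent to $\Theta$ and agree with $z_iE$ up to terms of order four. This lets us treat $\theta$ almost as if it were homogeneous.

\begin{lemma}\label{lem:euler}
Let $\gamma$ be a positive rational number.
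\begin{enumerate}
\item Every germ $w=v\theta^{-\gamma}$ with $v\in\m$ lies in $V^{\nu(w)}$.
\item If $2<\gamma\leq3$ and $\alpha_y(\Theta)\geq\gamma$ on a punctured neighbourhood of $0$, then $\alpha(X)\geq\gamma$.
\item If $\alpha_y(\Theta)\geq3$ on a punctured neighbourhood of $0$, then $\m^{m+1}\subseteq I_2(\Theta)$ at $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $n\geq1$, and consider the germs $w=z_ih\theta^{-\gamma}$ with $h$ a monomial of degree $n-1$. We have $Ew=w+z_iE(h\theta^{-\gamma})$. Replacing $z_iE$ by $\xi_i$ and using \eqref{eq:tangent}, we find
\[
(E+g)w\ \equiv\ (n+g-\gamma m)\,w\quad\text{modulo}\quad V^1\sD\cdot\m^n\theta^{-\gamma} .
\]
Let $\chi$ be maximal with $\m^n\theta^{-\gamma}\subseteq V^\chi$. One of these germs is nonzero in $\gr_V^\chi$, so $\chi=n+g-\gamma m$.

(2) The ideal $I_2((\gamma-2)\Theta)$ contains $\m^n$ at $0$ for some $n\geq 1$. By (1) and Lemma~\ref{lem:special}, $hP^{-\gamma}$ lies in $F_2$ for all forms $h$ of degree $n$. So $I_2((\gamma-2)X)$ is trivial.

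(3) In the notation of (H4), the class $\epsilon$ of $\partial_t^2\delta$ in $B/V^1B$ is supported at the origin. Let $n$ be maximal with $\m^n\epsilon\neq0$; we may assume $n\geq1$. For a form $h$ of degree $n-1$, we use \eqref{eq:tangent} and $\theta\partial_t^3\delta=(\partial_tt+2)\partial_t^2\delta$ to get
\[
0\ =\ \sum_j\partial_j(hs_{ij}\epsilon)\ =\ \big(n-1+2m-m(\partial_tt+2)\big)\,z_ih\,\epsilon .
\]
So $(n-1)/m$ is an eigenvalue of $\partial_tt$ on $B/V^1B$. Hence $n\leq m$, and (H4) gives the claim.
\end{proof}

\section{Complex multiplication}

In this section we prove Theorem~\ref{thm:cm}. We first reduce complex multiplication to the computation of a residue.

\subsection{A criterion}
Since $d\psi_u=d\varphi_u-\pi\,d\bar z_u$ and $d\varphi_u\wedge\omega_i=b_{iu}\,dz$, we have
\begin{equation}\label{eq:primitive}
\pi^2\,d\bar z_u\wedge d\bar z_v\wedge\omega_i\ =\ d\big(\psi_vb_{iu}\,dz-\pi\psi_u\,d\bar z_v\wedge\omega_i\big) .
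\end{equation}

\begin{proposition}\label{prop:criterion}
If $\Res(\varphi_vb_{iu})\in S_1$ for all $i,u,v$, then $A$ has complex multiplication.
\end{proposition}

\begin{proof}
Let $\Omega\subseteq\IH^{g-2}(\Theta,\CC)^+$ be the span of the $\omega_i$. By \eqref{eq:primitive} and the assumption, $q(H^{0,2}(A)\cdot\Omega)$ lies in $F^{g-1}$. It has type $(g-2,4)$, so it is zero. Also $H^{2,0}(A)\cdot\Omega=0$, since $F^g\HH^{g+1}(\sN)=0$. Finally, \eqref{eq:hess} gives
\begin{equation}\label{eq:action}
-2\pi\,q(d\bar z_u\wedge dz_j\wedge\omega_i)\ =\ \delta_{ui}z_j+\delta_{uj}z_i .
\end{equation}
In particular $qL:\Omega\to S_1$ is an isomorphism.

Let $H\subseteq\IH^{g-2}(\Theta)^+$ be the rational Hodge substructure of primitive classes orthogonal to $\ker q$. Then $\Omega\subseteq H_\CC$. As $L$ polarizes $H$, the morphism $qL$ is injective on $H$. By semisimplicity it has a left inverse $p$, which is a morphism of Hodge structures defined on $q(\IH^g(\Theta)^+)$. We get a morphism of rational Hodge structures
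\[
\rho:\ H^2(A)(1)\longrightarrow\End(H),\qquad \rho(c)(y)=pq(c\cdot y) .
\]
The operators $\rho(c)$ preserve $\Omega$. By \eqref{eq:action}, the map $H^{1,1}(A)\to\End(\Omega)$ is a nonzero multiple of $C\mapsto C+\mathrm{tr}(C)\,\mathrm{Id}$ on $g\times g$ matrices, so it is bijective. Thus $\Omega$ is a simple module over the algebra $R\subseteq\End(H_\CC)$ generated by the image of $\rho$. Its annihilator $\mathfrak p$ is a maximal two-sided ideal, and
\[
\rho^{-1}(\mathfrak p)\ =\ H^{2,0}(A)\oplus H^{0,2}(A) .
\]

The Mumford--Tate group of $H^1(A)\oplus H$ acts on $R$. It is connected and $R$ has finitely many maximal two-sided ideals, so it preserves $\mathfrak p$. Hence the Mumford--Tate group of $A$ preserves $H^{2,0}(A)\oplus H^{0,2}(A)$. Let $N$ be an element of type $(-1,1)$ of its Lie algebra. For $a,b\in H^{1,0}(A)$, the class $Na\wedge b+a\wedge Nb$ has type $(1,1)$, so it must vanish. This forces $N=0$. By conjugation, the Lie algebra has type $(0,0)$. So the Hodge cocharacter is central, and the Mumford--Tate group equals its connected centre.
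\end{proof}

\subsection{Proof of Theorem~\ref{thm:cm}}
In this subsection $m\geq5$, and $\alpha_y(\Theta)\geq2+4/m$ on a punctured neighbourhood of the origin. By Lemma~\ref{lem:euler}, $\alpha(X)\geq2+4/m$.

\begin{lemma}\label{lem:quintic}
Let $y=\sum y_k\partial_k$ have quintic coefficients, and suppose that $P$ divides $yP$. Then
\[
y_k\ =\ pz_k+\sum_l\beta_{kl}P_l ,
\]
where $p$ is a quartic and $(\beta_{kl})$ is a skew matrix of forms of degree $6-m$.
\end{lemma}

\begin{proof}
Consider the Hodge module on $\PP$ given by the homogeneous sections of degree zero of $\CC[z,1/P]P^{-4/m}$. By (H1), it has $F_k\simeq\sO_\PP(km+4)$ for $k\leq2$. Twisting a graded piece of its de Rham complex by $\sO_\PP(-1)$ gives
\[
\Omega_\PP^{g-4}(3)\longrightarrow\Lambda^2T_\PP(4-m)|_X\longrightarrow T_\PP(4)|_X\longrightarrow\gr_3^F\otimes\,\Omega_\PP^{g-1}(-1),
\]
in degrees $g-4,\dots,g-1$. Up to a constant, the middle map is contraction with $dP$. The field $y$ is a section of the third term. It is a cocycle, because tangency to $X$ means that its differential stays in $F_2$.

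The hypercohomology in degree $g-2$ vanishes by (H3), and $H^1(\Omega_\PP^{g-4}(3))=0$. So $y$ comes from a global section of the second term. This section lifts to $\PP$, since $H^1(\Omega_\PP^{g-3}(3))=0$, and is therefore given by a matrix $\beta$ as above. This proves the formula modulo $P$. A remainder $c_kP$ can occur only if $m=5$, and by Euler's formula it has the required form as well.
\end{proof}

\begin{lemma}\label{lem:flat}
There is a quadratic form $Q$ with $G=\frac12QP$ and $s_{ij}=(1+Q)z_iz_j+O(z^6)$.
\end{lemma}

\begin{proof}
Let $\sigma_{ij}$ be the quartic part of $s_{ij}$. In degree $m+3$, equation \eqref{eq:tangent} reads
\begin{equation}\label{eq:quartic}
\sum_k\sigma_{jk}P_k+2z_jG\ =\ \tfrac12P\sum_k\partial_k\sigma_{jk} .
\end{equation}
So Lemma~\ref{lem:quintic} applies to the fields $\sum_k(z_i\sigma_{jk}-z_j\sigma_{ik})\partial_k$, and gives
\[
z_i\sigma_{jk}-z_j\sigma_{ik}\ =\ p_{ij}z_k+\sum_l\beta_{ij,kl}P_l ,
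\]
with $p$ and $\beta$ skew in $i,j$. Taking the exterior product with $z$ in these two indices yields
\[
(z\wedge p)\,z_k+\sum_l(z\wedge\beta_{kl})\,P_l\ =\ 0 .
\]
Multiplying by $P_k$ and summing over $k$ shows that $z\wedge p=0$. The entries of $z\wedge\beta_{kl}$ have degree at most $2$, so they vanish by Lemma~\ref{lem:quadratic}. By exactness of the Koszul complex of $z$, we conclude that
\[
\sigma_{jk}\ =\ z_j\eta'_k+\eta''_jz_k+\sum_lc_{jkl}P_l ,
\]
with cubics $\eta'_k,\eta''_j$ and constants $c_{jkl}$ that are skew in $k,l$.

Now take the skew part in $j,k$, and then the exterior product with $z$. Lemma~\ref{lem:quadratic} shows that $c_{jkl}$ is symmetric in $j,k$. Being also skew in $k,l$, it is zero. So $\sigma_{jk}=z_j\eta_k+z_k\eta_j$ for a cubic field $\eta$, and \eqref{eq:quartic} becomes
\[
z_j\big(\eta(P)+2G-\tfrac12P\dv(\eta)\big)\ =\ \tfrac32P\,\eta_j .
\]
Hence $\eta=\frac12QE$ for a quadratic form $Q$, and $\sigma_{jk}=Qz_jz_k$. Substituting this in \eqref{eq:quartic} gives $G=\frac12QP$.
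\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cm}]
By Lemma~\ref{lem:flat}, we have $T_{ij}=z_iz_j/P^2$ and $\varphi_u=P_u/P+\frac12\partial_uQ$, up to terms whose degree exceeds the leading one by at least four. Therefore
\[
(\varphi_vb_{iu})_0\ =\ \frac{z_i\,(P_v\,\partial_uQ-P_u\,\partial_vQ)}{2P^3} .
\]
Since $P_v/P^3=-\frac12\partial_v(P^{-2})$, this equals a linear form divided by $P^2$, modulo partial derivatives. So $\Res(\varphi_vb_{iu})\in S_1$, and Proposition~\ref{prop:criterion} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Hodge ideals commute with restriction to general fibres of a family \cite[\S13]{MP19b}. By (H1) and noetherian induction, the ppavs in question form a constructible subset of the moduli space. Abelian varieties with complex multiplication are defined over number fields. So this subset is countable, hence finite.
\end{proof}

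\section{The dimension of the singular locus}

In this section we work under the assumptions of Theorem~\ref{thm:sing}. Write
\[
J=(\theta,\theta_1,\dots,\theta_g),\qquad f=\sum_ib_{ii},\qquad e=\tfrac12\sum_iD_i\theta_i,\qquad n_u=\sum_iD_i\theta_{iu} .
\]

\subsection{The other singular points}
We begin with the behaviour of the matrix away from the origin.

\begin{lemma}\label{lem:other}
Let $p\neq0$ be a singular point of $\Theta$.
\begin{enumerate}
\item If $p$ is isolated, then all $s_{ij}$ and $D_i$ lie in $J$ at $p$.
\item If $n_u(p)\neq0$ for some $u$, then $\theta=y_1^2+\dots+y_r^2$ in suitable coordinates at $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider the Brieskorn lattice $\Omega^g/d\theta\wedge d\Omega^{g-2}$ at $p$. It embeds in the piece $V^{\alpha_p}$ of the Gauss--Manin system, and the forms vanishing at $p$ land in $V^{>\alpha_p}$, see \cite[4.11]{DS}. Let $\xi$ be a holomorphic vector field with $\dv(\xi/\theta^2)=0$, and put $D=\dv(\xi)$. Then $d\theta\wedge\iota_\xi dz=\frac12\theta D\,dz$, which says that $\partial_tt\,[D\,dz]=2[D\,dz]$. Recall that $\alpha_p\geq2$. If $\alpha_p>2$ or $D(p)=0$, it follows that $[D\,dz]=0$, and so $D=\sum c_k\theta_k$. In that case $\xi-\frac12\theta\sum c_k\partial_k$ is a syzygy of the regular sequence $(\theta_k)$, so the coefficients of $\xi$ lie in $J$.

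It remains to see that $\alpha_p>2$ if some $D_i(p)\neq0$. Centre the coordinates at $p$. By the symmetry of $(s_{ij})$, the above applies to $z_i\xi_j-z_j\xi_i$, whose divergence is $z_iD_j-z_jD_i$. These functions therefore lie in $J$, and their linear parts span a space of dimension $g-1$. So the Hessian of $\theta$ has rank at least $6$, and $\alpha_p\geq3$.

(2) Equation \eqref{eq:tangent} is an identity between the symmetric tensor $s$ and the vector field $\sum D_i\partial_i$, so we may write it in any coordinates. Choose them so that $\theta=\sum_{a\leq r}y_a^2+h(x)$ with $h\in\m^3$. The assumption means that $D_a(p)\neq0$ for some index $a$ of a $y$-coordinate. Let $j$ run over the $x$-coordinates. The $a$-th equation, restricted to $y=0$, gives $\frac12D_ah=\sum_js_{aj}\partial_jh$. The $j$-th equation, differentiated in $y_a$ and restricted to $y=0$, gives $s_{aj}\in(h,\partial h)$. Hence $h\in(h,\partial h)\cdot(\partial h)$. Comparing orders of vanishing, we get $h=0$.
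\end{proof}

\subsection{A second differential equation}
From \eqref{eq:tangent} and its divergence we get $\sum s_{ij}\theta_i\theta_j=\theta e$ and $\sum s_{ij}\theta_{ij}\equiv-e$ modulo $\theta$. Expanding the derivatives of $\varphi$ then gives
\begin{equation}\label{eq:poles}
\begin{aligned}
f\ &\equiv\ -\frac{2e}{\theta^3}&&\text{modulo }\ \sO/\theta^2,\\
\sum_{i,j}T_{ij}\varphi_{iju}\ &\equiv\ \frac{3e\,\theta_u}{\theta^4}+\frac{\sum s_{ij}\theta_{iju}-n_u}{\theta^3}&&\text{modulo }\ J/\theta^3 .
\end{aligned}
\end{equation}
Note also that $e\in J$, that $\partial_ue\equiv\frac12n_u$ modulo $J$, and that $J/\theta^3=F_1\sD\cdot\sO_A(2\Theta)$.

\begin{proposition}\label{prop:second}
There is a section $s_0$ of $2\Theta$ with $s_0(0)=1-m/2$ such that $f^*=-f/2+s_0/\theta^2$ satisfies
\[
\sum_{i,j}T_{ij}\,d\varphi_{ij}+df^*\ =\ 0 .
\]
Equivalently, the fields $\eta_u=\sum_ib_{iu}\partial_i+f^*\partial_u$ have zero divergence.
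\end{proposition}

\begin{proof}
Start with any $s_0$ having the required value at the origin. By the symmetry of $(T_{ij})$,
\[
\dv(\eta_u)\ =\ \sum_{i,j}T_{ij}\varphi_{iju}+\partial_uf^* .
\]
We first show that this function and the coefficients of $\eta_u$ are sections of $F_2\sM$.

We have $b_{iu}=\frac12\sum_j\partial_j(\partial_us_{ij}/\theta^2)$, so $b_{iu}$ and $f$ lie in $F_2\sM$. By \eqref{eq:poles}, the poles of order four cancel in $\dv(\eta_u)$, and
\[
\theta^3\dv(\eta_u)\ \equiv\ \sum s_{ij}\theta_{iju}-\tfrac12n_u\quad\text{modulo } J .
\]
Away from the origin, the claim now follows from (H1) where $\alpha_y\geq3$, and from Lemma~\ref{lem:other}(1) at isolated singular points. At the origin, Lemma~\ref{lem:euler}(3) says that $F_2\sM$ contains every germ with a pole of order at most three and $\nu\geq0$. The leading terms of $f$, $f^*$ and $\eta_u$ are
\[
-\frac{m}{P^2},\qquad\frac1{P^2},\qquad-\frac{P_u}{P^3}E+\frac1{P^2}\partial_u .
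\]
The last one has zero divergence, because $g=2m-1$. By parity, $\nu(\dv\eta_u)\geq0$ and $\nu(f+mf^*)\geq1$. This proves the claim.

The form $\dv(\eta_u)\,dz$ is exact on $U$. The sheaves $F_k\sM$ are acyclic, so by (H3) we have $\dv(\eta_u)=\dv(Y_u)$ for a field $Y_u$ with coefficients $Y_{ui}\in H^0(F_1\sM)$. The closed form $\varpi_u=\iota_{\eta_u-Y_u}dz$ defines a class in $F^{g-3}H^{g-1}(U)$, and
\begin{equation}\label{eq:relation}
dz_i\wedge\varpi_u\ =\ d\varphi_u\wedge\omega_i+\delta_{iu}f^*dz-Y_{ui}\,dz .
\end{equation}

Write $I^p=\bigoplus_qI^{p,q}$. The classes in $F^{g-2}H^{g-1}(U)$ are represented by closed forms with coefficients in $F_1\sM$. So, after changing $Y_u$, we may assume that $[\varpi_u]\in I^{g-3}$. By \eqref{eq:even}, after subtracting one section of $F_1\sM$ from $f^*$ and from every $Y_{uu}$, we may also assume that $[f^*dz]\in I^{g-2}$. This does not change $s_0(0)$. Finally, $[d\varphi_u]=\pi[d\bar z_u]$ on $U$, so $[d\varphi_u\wedge\omega_i]\in I^{g-2}$. Now \eqref{eq:relation} shows that $[Y_{ui}\,dz]$ lies in $I^{g-2}\cap F^{g-1}=0$. By \eqref{eq:even}, $Y_{ui}=0$.
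\end{proof}

The factor $g-5=2(m-3)$ appears when this equation is expanded at the origin.

\begin{corollary}\label{cor:trace}
Near the origin $f=h/\theta^2+f^+$, where $h$ is an even polynomial and $\nu(f^+)\geq3$.
\end{corollary}

\begin{proof}
Let $f_1$ and $f_1^*$ be the second terms in the expansions of $f$ and $f^*$. They are homogeneous functions of degree $2-2m$. Since $\varphi=\log P+G/P+\cdots$, contracting the equation of Proposition~\ref{prop:second} with $E$ gives
\[
-2f_1+\frac{4G}{P^3}+(2-2m)f_1^*\ =\ 0 .
\]
We work modulo quadratic forms divided by $P^2$. Then $f_1^*\equiv-\frac12f_1+(m-2)G/P^3$, and we obtain
\[
(m-3)\Big(f_1-\frac{2mG}{P^3}\Big)\ \equiv\ 0 .
\]
The expression in parentheses is the term of degree $2-2m$ in $f+m/\theta^2$, which has no lower terms. As $m\neq3$ and $f$ is even, the statement follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sing}}
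We divide the proof into three steps.

\smallskip
\noindent\fbox{\textit{Step 1}} $A$ has complex multiplication.

The function $\eta_u(\varphi_v)=\sum T_{ij}\varphi_{ju}\varphi_{iv}+f^*\varphi_{uv}$ is symmetric in $u$ and $v$. So, by Proposition~\ref{prop:second}, the field $\zeta=\varphi_v\eta_u-\varphi_u\eta_v$ has zero divergence. Its $i$-th coefficient is $\dv(z_i\zeta)$ and thus has zero residue. The same holds for
\[
\varphi_vb_{iu}+\varphi_ub_{iv}\ =\ \dv(\varphi_u\varphi_v\,\xi_i/\theta^2) .
\]
Adding the two relations, we get
\[
2\Res(\varphi_vb_{iu})\ =\ \delta_{iv}\Res(\varphi_uf^*)-\delta_{iu}\Res(\varphi_vf^*) .
\]
By Corollary~\ref{cor:trace}, $f^*=h^*/\theta^2-f^+/2$ with $h^*$ holomorphic and even. Hence $\Res(\varphi_uf^*)=\frac12\Res(\partial_uh^*/\theta^2)\in S_1$, and Proposition~\ref{prop:criterion} applies.

\smallskip
\noindent\fbox{\textit{Step 2}} The class $c_v=\sum_id\bar z_i\wedge d\bar z_v\wedge\omega_i\in\HH^{g+1}(\sN)^+$ is nonzero.

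For $i\neq v$, relation \eqref{eq:relation} gives $dz_i\wedge\varpi_v=\pi\,d\bar z_v\wedge\omega_i$ in $H^g(U)$. This remains true if we replace $[\varpi_v]$ by its component of type $(g-3,3)$. By (H3), that component lifts to a class $\varpi\in\HH^{g-1}(\sN)^+$ of the same type. The group $\HH^g(\ker r)$ injects into $H^g(U)$, so the relation holds there too. By \eqref{eq:action},
\[
q(dz_v\wedge dz_i\wedge\varpi)\ =\ \pi\,q(dz_v\wedge d\bar z_v\wedge\omega_i)\ =\ \tfrac12z_i\qquad\text{for } i\neq v .
\]
Summing over $i$ and using \eqref{eq:dual}, we find that $(\varpi,\overline{c_v})$ is a nonzero multiple of $g-1$.

\smallskip
\noindent\fbox{\textit{Step 3}} At some point $\Theta$ is a quadric cone of rank six.

Suppose not. Let $\sN'=\sN+\sD\cdot\sO_A(2\Theta)$. By (H2), it equals $\sN$ outside the origin and the isolated singular points. It contains $J/\theta^3$, and hence $f$. We claim that it also contains $\varphi_vf$. By \eqref{eq:poles},
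\[
\varphi_vf\ \equiv\ \tfrac23\,\partial_v\Big(\frac e{\theta^3}\Big)-\frac{2\,\partial_ve}{3\theta^3}\ \equiv\ -\frac{n_v}{3\theta^3}\quad\text{modulo }\sN' .
\]
At isolated singular points other than the origin, the claim follows from Lemma~\ref{lem:other}(1).

Next, remove these points and the origin. On the remaining open set $F_1(\sM/\sN)=0$, while $F_2(\sM/\sN)$ is the image of $\sO_A(3\Theta)$ and has support $Z=\{\alpha_y(\Theta)=3\}$. So it is the lowest Hodge piece of the largest submodule of $\sM/\sN$ supported on $Z$. It is therefore killed by the ideal of $Z$ \cite[Lemme~3.2.6]{S88}. By Lemma~\ref{lem:other}(2) and our assumption, $n_v$ vanishes on $Z$. This proves the claim away from the origin.

At the origin, write $f=h/\theta^2+f^+$ as in Corollary~\ref{cor:trace}. Then $\varphi_vh/\theta^2\in\sN'$. By what we have just shown, the image of $\varphi_vf^+$ in $\sM/\sN$ is supported at the origin. It lies in $V^{>0}$ by Lemma~\ref{lem:euler}(1). A module supported at the origin has $V^{>0}=0$, so $\varphi_vf^+\in\sN$. The claim is proved.

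By \eqref{eq:primitive}, we have $\pi^2c_v=[d\Psi]$, where
\[
\Psi\ =\ \psi_vf\,dz-\pi\,d\bar z_v\wedge\sum_i\psi_i\omega_i .
\]
Since $\sum_i\varphi_iT_{ij}=D_j/2\theta^2$, the claim shows that $\Psi$ has coefficients in $\sN'$. So $c_v$ is the image of a class in $\HH^g(\sN'/\sN)^+$ under the connecting map. The module $\sN'/\sN$ has finite support. Hence this group is spanned by classes of germs $h\,dz/\theta^2$ at finitely many points, with $h$ odd at the origin. All such germs lie in $F_1\sM\otimes\Omega^g$. Therefore $c_v\in F^{g-1}\HH^{g+1}(\sN)$. But $c_v$ has type $(g-2,4)$, so $c_v=0$, contradicting Step~2.

\smallskip
By Step 3, $\Sing(\Theta)$ has a component of dimension $g-6$. By (H1), $I_2(\Theta)$ would vanish along any component of larger dimension, and this is excluded by the assumption on the minimal exponent. \qed

\end{document}
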